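\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{ques}[prop]{Question}
\newtheorem{rema}[prop]{Remark}

\def\ra{\rightarrow}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\fS{{\mathfrak S}}
\def\fm{{\mathfrak m}}
\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\rH{{\mathrm H}}
\def\Br{\mathrm{Br}}
\def\CH{\mathrm{CH}}
\def\Pic{\mathrm{Pic}}
\def\Hom{\mathrm{Hom}}
\def\disc{\mathrm{disc}}
\def\red{\mathrm{red}}

\title[Torsors and inseparable reduction]{Torsors, inseparable reduction, and stable rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

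\begin{document}

\begin{abstract}
We obtain an obstruction to retract rationality from inseparable reduction. We use it to exhibit geometrically rational threefolds, and universal torsors over conic bundle surfaces, which have rational points and are stably rational over extensions of coprime degrees, but are not retract rational.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic zero and $X$ a smooth projective geometrically rational variety over $k$. It is {\em stably rational} if some product $X\times\bP^n$ is rational over $k$. It is {\em retract rational}, a weaker property, if its identity map is a composition of rational maps
$$
X\dashrightarrow \bP^n\dashrightarrow X.
$$
The principal necessary conditions for stable rationality are that
\begin{itemize}
\item $X$ has a rational point;
\item the Galois module $\Pic(\bar X)$ is stably permutation;
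\item the unramified cohomology of $X$ comes from the ground field;
\item $X$ is universally $\CH_0$-trivial.
\end{itemize}
In the other direction, the main source of constructions is the method of universal torsors \cite{CTS87}, \cite{BCTSSD}, carried over to group actions in \cite{HT}. Its first success was the stable rationality of the Ch\^atelet surfaces
\begin{equation}
\label{eqn:chatelet}
y^2-az^2=P(x),\quad \deg(P)=3,\quad a=\disc(P).
\end{equation}

How far are the necessary conditions from being sufficient? The last two are subject to restriction and corestriction, so that they hold automatically for the varieties in the following question.

\begin{ques}
\label{ques:main}
Assume that $X(k)\neq\emptyset$ and that $X$ is stably rational over two finite extensions of $k$ of coprime degrees. Is $X$ retract rational over $k$?
\end{ques}

The answer is positive for compactifications of tori, see \cite{Scavia}. It is also positive for quartic del Pezzo surfaces, by the theorem of Tschinkel and Zhang on the rationality of their universal torsors \cite[Cor.~1.2]{TZ}. We show that it is negative in dimension three, and already for a fiber product of two of the stably rational surfaces \eqref{eqn:chatelet}.

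\begin{theo}
\label{thm:threefold}
Let $Y$ be a smooth projective model, over $k=\bQ(t)$, of the threefold
$$
y_1^2+3z_1^2=x^3+t^2,\qquad y_2^2+3t(t+4)z_2^2=x^3+3tx+t^2.
$$
Then
\begin{itemize}
\item $Y$ is rational over an extension of degree $4$ and over an extension of odd degree;
\item $Y(k)\ne\emptyset$, the module $\Pic(\bar Y)$ is stably permutation, and $Y$ is universally $\CH_0$-trivial;
\item $Y$ has at least two $R$-equivalence classes over $k$, and infinitely many over an extension of $k$.
\end{itemize}
In particular, $Y$ is not retract rational. Threefolds with the same properties exist over $k_0(s,t)$, for every field $k_0$ of characteristic zero, e.g., over $\bC(s,t)$.
\end{theo}

The same phenomenon occurs for universal torsors over surfaces, whose rationality was asked about by Colliot-Th\'el\`ene and Sansuc \cite[\S 2.8]{CTS87}.

\begin{theo}
\label{thm:torsor}
There exist a conic bundle $X\ra\bP^1$ over $k=\bQ(t)$, with eight singular geometric fibers, and a universal torsor $\cP\ra X$ with a rational point, such that
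\begin{itemize}
\item $\cP$ is stably rational over an extension of degree $4$ and over an extension of odd degree;
\item smooth compactifications of $\cP$ are universally $\CH_0$-trivial;
\item $\cP$ is not retract rational.
\end{itemize}
Moreover, $X$ has two rational points which are $R$-equivalent over each of these extensions, but not over $k$.
\end{theo}

Thus no condition on unramified cohomology or on $\CH_0$ of the torsor can repair the criterion of Colliot-Th\'el\`ene and Sansuc.

The closest earlier work is that of Scavia, Tschinkel, and Zhang \cite{STZ}, who found the first universal torsors over surfaces which have rational points and are not retract rational. Their examples are detected by unramified cohomology, by zero-cycles, or by specializing rational curves to a smooth elliptic curve. The first two tools are unavailable here. The third, as it stands, gives an obstruction that survives extensions of odd degree. We borrow their use of Gauss valuations \cite[Prop.~3.1]{STZ}, as well as the shape of the conic bundle and the choice of points in \cite[\S 4]{STZ}.

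The new ingredient is to specialize instead to the curve
$$
y^2=x^3+c
$$
over an imperfect field of characteristic $3$, in which $c$ is not a cube. This is the classical example of change of genus \cite{Tate}: the curve is regular of genus one, and becomes rational once we adjoin $\sqrt[3]{c}$. The resulting obstruction is destroyed by a wildly ramified cubic extension, and also by a tamely ramified quadratic extension, which is why transfers do not see it.

Rationally connected complex varieties which are universally $\CH_0$-trivial but not retract rational were constructed by Fiammengo and L\"uders \cite{FL} and, as reported there, by Ottem. Those varieties are not geometrically rational.

Our results stop short of dimension two. We do not answer Question~\ref{ques:main} for surfaces, and we do not decide whether universal torsors over cubic surfaces are rational.

\

Section~\ref{sect:back} collects what we need about $R$-equivalence and torsors. The obstruction is established in Section~\ref{sect:insep}. Theorems~\ref{thm:threefold} and~\ref{thm:torsor} are proved in Sections~\ref{sect:threefold} and~\ref{sect:torsor}.

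\section{$R$-equivalence, zero-cycles, and torsors}
\label{sect:back}

In this section, $X$ is a smooth projective geometrically rational variety over a field $k$ of characteristic zero.

\subsection{$R$-equivalence}
\label{sect:R}

For an extension $L/k$, {\em $R$-equivalence} on $X(L)$ is generated by the pairs $(\gamma(0),\gamma(\infty))$, where $\gamma:\bP^1_L\ra X_L$ is a morphism. The set $X(L)/R$ is a birational invariant \cite[Prop.~10]{CTS77}. If $X$ is retract rational, it has exactly one element, for every $L$, see \cite[\S 8]{KS}.

\subsection{Zero-cycles}

We call $X$ {\em universally $\CH_0$-trivial} if the degree map $\CH_0(X_F)\ra\bZ$ is bijective for every field $F\supseteq k$. All unramified cohomology of $X$ is then constant \cite[Thm.~2.11]{Merk}. The following observation is standard.

\begin{lemm}
\label{lemm:transfer}
Under the assumptions of Question~\ref{ques:main}, $X$ is universally $\CH_0$-trivial.
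\end{lemm}

\begin{proof}
Let $L$ be one of the two extensions. The algebra $F\otimes_kL$ is a product of fields over which $X$ is stably rational. Pulling back and pushing forward, we see that $[L:k]$ annihilates the kernel of the degree map on $\CH_0(X_F)$. So this kernel is zero. The rational point gives surjectivity.
\end{proof}

\subsection{Universal torsors}
\label{sect:univ}

Let $S$ be the torus with character module $\Pic(\bar X)$. Torsors over $X$ under a torus, of a given type, differ by torsors over $k$. For each $O\in X(k)$ there is a universal torsor
$$
\cP\ra X
$$
under $S$, unique up to isomorphism, whose fiber over $O$ is trivial \cite[\S 2]{CTS87}. The class in $\rH^1(k,S)$ of the fiber over a rational point depends only on the class of that point in $\CH_0(X)$ \cite[Prop.~12]{CTS77}.

\begin{lemm}
\label{lemm:contract}
Let $X\ra X'$ be the blowup of a closed point on a surface, and $\cP'\ra X'$ the universal torsor which is trivial over the image of $O$. Then $\cP$ and $\cP'$ are stably birational.
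\end{lemm}

\begin{proof}
The module $\Pic(\bar X)$ is the direct sum of $\Pic(\bar X')$ and a permutation module, so that $S=S'\times S''$ with $S''$ quasi-trivial. The $S'$-torsor $\cP/S''$ and the pullback of $\cP'$ have the same type and are trivial over $O$. Hence they are isomorphic. The torus $S''$ is rational, and $\cP\ra\cP/S''$ is generically trivial by Hilbert's Theorem 90.
\end{proof}

We will also use a theorem of Colliot-Th\'el\`ene and Skorobogatov \cite[Thm.~1]{CTSk}: over a relatively minimal conic bundle with base $\bP^1$ and four singular geometric fibers, every universal torsor with a rational point is rational.

\section{Inseparable reduction}
\label{sect:insep}

\subsection{Rational functions over imperfect fields}

A rational function cannot ramify above an inseparable point:

\begin{lemm}
\label{lemm:simple}
Let $\kappa$ be a field of characteristic $p>0$ and $h\in\kappa[x]$ a monic irreducible polynomial with $h'=0$. Let $\varphi\in\kappa(u)$ be nonconstant. Then $h(\varphi)$ vanishes at some closed point of $\bP^1_\kappa$. All its zeros are simple, and none of them is $\kappa$-rational.
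\end{lemm}

\begin{proof}
The zeros are the preimages, under the finite surjective morphism $\varphi$, of the closed point $\{h=0\}$. This point has degree greater than one, so it remains to see that the zeros are simple.

Since $h$ is an irreducible polynomial in $x^p$, one of its coefficients is not a $p$-th power. Choose a derivation $\partial$ of $\kappa$ which is nonzero on that coefficient, and let $h^{\partial}$ be the result of applying $\partial$ to the coefficients of $h$. This is a nonzero polynomial of degree less than $\deg(h)$, hence prime to $h$.

Extend $\partial$ to $\kappa(u)$ by $\partial u=0$. It preserves $\kappa[u]$ and $\kappa[u^{-1}]$, and thus every local ring $(\cO,\fm)$ of $\bP^1_\kappa$. By the Leibniz rule, $\partial(\fm^2)\subseteq\fm$. Now suppose that $h(\varphi)\in\fm$. Then $\varphi\in\cO$, and
$$
\partial\big(h(\varphi)\big)=h^{\partial}(\varphi)+h'(\varphi)\,\partial\varphi=h^{\partial}(\varphi)
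$$
is a unit of $\cO$. Therefore $h(\varphi)\notin\fm^2$.
\end{proof}

\subsection{Gauss valuations}
\label{sect:gauss}

Let $K$ be a field of characteristic zero with a valuation $v$, of any rank. We write $\Gamma$ for the value group, $\cO_K$ for the valuation ring, $\kappa$ for the residue field, and
$$
\red:\bP^1(K)\ra\bP^1(\kappa)
$$
for the reduction map. Each $\delta\in\Gamma\otimes\bQ$ determines a valuation of $K(T)$,
$$
w_\delta\Big(\sum_j c_jT^j\Big)=\min_j\,\big(v(c_j)+j\delta\big),
$$
with value group $\Gamma_\delta=\Gamma+\bZ\delta$. Let $e=[\Gamma_\delta:\Gamma]$ and choose $d\in K$ with $v(d)=e\delta$. The residue field of $w_\delta$ is the rational function field $\kappa(u)$, where $u$ is the class of $T^e/d$. It is essential for us that the field of constants is still $\kappa$. We record two facts.
\begin{itemize}
\item[(a)] Every element of $K(T)^\times$ is the product of a monomial $cT^j$ and a unit for $w_\delta$. A monomial of value zero has residue in $\kappa^\times u^{\bZ}$.
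\item[(b)] The kernel of $\Gamma/2\Gamma\ra\Gamma_\delta/2\Gamma_\delta$ has order at most two. Indeed, it is isomorphic to the $2$-torsion subgroup of the cyclic group $\Gamma_\delta/\Gamma$.
\end{itemize}
The next statement is contained in the proof of \cite[Prop.~3.1]{STZ}.

\begin{lemm}
\label{lemm:newton}
Let $f\in K(T)$ satisfy $\red(f(0))\neq\red(f(\infty))$. Then, for some $\delta$, the function $f$ is a unit for $w_\delta$ and its residue in $\kappa(u)$ is nonconstant.
\end{lemm}

\begin{proof}
Write $f=f_0/f_1$ with coprime polynomials, and
$$
(f_0,f_1)=\sum_{l=0}^nC_lT^l,\quad C_l\in K^2,\quad C_0\ne0,\quad C_n\neq0.
$$
Then $[C_0]=f(0)$ and $[C_n]=f(\infty)$ in $\bP^1(K)$. For $C_l\neq0$, let $\mu_l$ be the smaller of the valuations of its entries. The lower convex hull of the points $(l,\mu_l)$ runs from $l=0$ to $l=n$. It therefore has consecutive vertices $i<j$ with $\red([C_i])\neq\red([C_j])$. Put
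$$
\delta=(\mu_i-\mu_j)/(j-i),
$$
so that $\mu_l+l\delta$ is minimal for both $l=i$ and $l=j$. Divide $f_0$ and $f_1$ by $cT^i$, where $v(c)=\mu_i$, and take residues. We obtain a pair of Laurent polynomials in $u$, two of whose coefficient vectors are linearly independent. These Laurent polynomials are thus linearly independent over $\kappa$, and their quotient is the residue of $f$.
\end{proof}

\subsection{The obstruction}

We denote by $(a,b)$ the Brauer class of a quaternion algebra.

\begin{prop}
\label{prop:obstruction}
Assume that $\kappa$ has positive characteristic. Let $a_1,a_2\in K^\times$ and $F_1,F_2\in\cO_K[x]$ be such that
\begin{itemize}
\item $v(a_1)$ and $v(a_2)$ are linearly independent in $\Gamma/2\Gamma$;
\item each reduction $\bar F_i\in\kappa[x]$ is nonzero and has an inseparable irreducible factor of odd multiplicity.
\end{itemize}
Let $f\in K(T)$ be nonconstant, and assume that both classes
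$$
(a_i,F_i(f))\in\Br(K(T))
$$
come from $\Br(K)$. Then $\red(f(0))=\red(f(\infty))$.
\end{prop}

\begin{proof}
Evaluate the two classes at a $K$-point where the functions $F_i(f)$ take finite nonzero values $\lambda_i$. We find $(a_i,F_i(f))=(a_i,\lambda_i)$, and hence
\begin{equation}
\label{eqn:norm}
F_i(f)=\lambda_i(A_i^2-a_iB_i^2),\quad A_i,B_i\in K(T).
\end{equation}
Suppose that the conclusion fails. Take $w=w_\delta$ as in Lemma~\ref{lemm:newton}, and let $\varphi\in\kappa(u)$ be the residue of $f$. It is transcendental over $\kappa$. So $F_i(f)$ is a unit, with residue $\bar F_i(\varphi)$.

By (b), we may choose $i$ with $v(a_i)\notin2\Gamma_\delta$. For this $i$, the two terms on the right of \eqref{eqn:norm} have different values. Consequently, $\bar F_i(\varphi)$ is the residue of a unit of the form $\lambda C^2$, with $\lambda\in K^\times$ and $C\in K(T)^\times$. Applying (a) to $C$, we get
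$$
\bar F_i(\varphi)=\epsilon\, u^jg^2,\quad \epsilon\in\kappa^\times,\quad j\in\bZ,\quad g\in\kappa(u)^\times.
$$
This function has even order at all closed points other than $0$ and $\infty$.

On the other hand, let $h$ be an inseparable monic irreducible factor of $\bar F_i$, of odd multiplicity $n$. By Lemma~\ref{lemm:simple}, $h(\varphi)$ has a simple zero at a closed point which is not rational. At that point, $\bar F_i(\varphi)$ has order $n$. This is a contradiction.
\end{proof}

\subsection{A valuation of residue characteristic three}
\label{sect:valuation}

Our ground fields, and their valuations, are as follows.
\begin{itemize}
\item Let $k=\bQ(t)$ and $\Lambda=\bZ[\frac12][t]$. With $v_3$ the $3$-adic valuation, put
$$
v\Big(\sum c_jt^j\Big)=\min\,(v_3(c_j),j)\in\bZ^2.
$$
\item Let $k=k_0(s,t)$ and $\Lambda=\bZ[\frac12][s,t]$. Extend $v_3$ to $k_0$, with value group $\Gamma_0$, and put
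$$
v\Big(\sum c_{ij}s^it^j\Big)=\min\,(v_3(c_{ij}),i,j)\in\Gamma_0\oplus\bZ^2.
$$
\end{itemize}
The minima are taken over nonzero coefficients, in the lexicographic order. We write $\Gamma_k$ for the value group and $\kappa_0$ for the residue field.

Let $m$ be a monomial in $t$, respectively in $s$ and $t$, which is not a cube. Adjoin a variable $r$, and give $k(r)$ the Gauss valuation with
$$
v(r)=\tfrac23\,v(m).
$$
By Section~\ref{sect:gauss}, its value group $\Gamma$ contains $\Gamma_k$ with index three. In particular, $\Gamma_k/2\Gamma_k=\Gamma/2\Gamma$. Its residue field is $\kappa_0(c)$, where $c$, the class of $m^2/r^3$, is transcendental over $\kappa_0$.

Let $K$ be a strict henselization of $k(r)$. It has the same value group, and its residue field $\kappa$ is a separable closure of $\kappa_0(c)$. Thus $x^3+c$ is irreducible and inseparable over $\kappa$. Define
$$
\rho:\bP^1(K)\ra\bP^1(\kappa),\qquad x\mapsto\red(x/r).
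$$
Note that all elements of $3r^n\Lambda$, for $n\in\bZ$, have positive valuation.

\begin{coro}
\label{coro:main}
Let $F_1,F_2\in\Lambda[x]$ be congruent to $x^3+m^2$ modulo $3$. Let $a_1,a_2\in k^\times$ have linearly independent values in $\Gamma_k/2\Gamma_k$. If $f\in K(T)$ is nonconstant and both classes $(a_i,F_i(f))$ come from $\Br(K)$, then
$$
\rho(f(0))=\rho(f(\infty)).
$$
\end{coro}

\begin{proof}
The polynomials $r^{-3}F_i(rx)$ lie in $\cO_K[x]$ and reduce to $x^3+c$. Apply Proposition~\ref{prop:obstruction} to these polynomials and to $f/r$. The factor $r^{-3}$ changes the Brauer classes only by elements of $\Br(K)$.
\end{proof}

\section{Fiber products of Ch\^atelet surfaces}
\label{sect:threefold}

\subsection{The threefolds}

We keep the notation of Section~\ref{sect:valuation}. Put
$$
P_i=x^3+3q_ix+m^2,\qquad \disc(P_i)=-27(4q_i^3+m^4),\qquad i=1,2,
$$
with the following data:
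$$
\begin{array}{c|c|c|c|c|c}
k & m & q_1 & q_2 & a_1 & a_2\\
\hline
\bQ(t) & t & 0 & t & -3 & -3t(4+t)\\
k_0(s,t) & st & s & t & -3s(4+st^4) & -3t(4+s^4t)
\end{array}
$$
In both cases, $a_i$ equals $\disc(P_i)$ up to a square, and $v(a_1),v(a_2)$ are linearly independent modulo $2\Gamma_k$. The polynomials $P_1$ and $P_2$ are coprime. They are irreducible, even over $K$, because $r^{-3}P_i(rx)$ reduces to $x^3+c$.

Let $W\subset\bA^5$ be the smooth threefold given by
\begin{equation}
\label{eqn:W}
y_i^2-a_iz_i^2=P_i(x),\quad i=1,2.
\end{equation}
Choose a smooth projective compactification $Y$ of $W$ on which $x$ defines a morphism
$$
\pi:Y\ra\bP^1.
$$
The assertions of Theorem~\ref{thm:threefold} do not depend on the choice of a smooth projective model.

There is a rational point over $x=0$, with $y_i=m$ and $z_i=0$. There is also one over $x=\infty$. Indeed, both $P_i(T^{-2})$ are squares in $k((T))$. This gives a $k((T))$-point of $W$ with $x=T^{-2}$, which specializes to a $k$-point of $\pi^{-1}(\infty)$.

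\subsection{Rationality over extensions}

\begin{prop}
\label{prop:rational}
Let $L/k$ be an extension. Assume that, for each $i$, either $a_i$ is a square in $L$ or $P_i$ has a root in $L$. Then $W$ is rational over $L$.
\end{prop}

\begin{proof}
If $a_i$ is a square, the $i$-th equation takes the form $y_i'z_i'=P_i(x)$. It can then be replaced by one free variable.

Otherwise, write $P_i=(x-\theta_i)R_i$ with $\theta_i\in L$. Since
\begin{equation}
\label{eqn:disc}
\disc(P_i)=R_i(\theta_i)^2\,\disc(R_i),
\end{equation}
the quadratic $R_i$ is the norm of a linear polynomial over $L(\sqrt{a_i})$. Dividing $y_i+\sqrt{a_i}z_i$ by that linear polynomial, we replace the $i$-th equation with
$$
y_i^2-a_iz_i^2=x-\theta_i.
$$
If this happens for one index only, we solve for $x$. If it happens for both, we eliminate $x$ and arrive at
$$
(y_1-y_2)(y_1+y_2)=a_1z_1^2-a_2z_2^2+\theta_2-\theta_1,
$$
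which we solve for $y_1+y_2$.
\end{proof}

This applies to $k(\sqrt{a_1},\sqrt{a_2})$, of degree $4$. It also applies to an extension of odd degree, obtained by adjoining a root of $P_1$ and then a root of an irreducible factor of $P_2$ of odd degree. By Lemma~\ref{lemm:transfer}, $Y$ is universally $\CH_0$-trivial.

\begin{prop}
\label{prop:pic}
The Galois module $\Pic(\bar Y)$ is stably permutation.
\end{prop}

\begin{proof}
Let $U_i$ be the surface $y_i^2-a_iz_i^2=P_i(x)\neq0$, and $X_i$ a smooth projective compactification. By \cite[Thm.~1]{BCTSSD}, $X_i$ is stably rational, so that
$$
N:=\Pic(\bar X_1)\oplus\Pic(\bar X_2)
$$
is stably permutation. Put $U=U_1\times_{\bA^1}U_2\subset W$. Over $\bar k$, each of $U_1,U_2,U$ is the product of a torus and an open subset of $\bA^1$, and has trivial Picard group. The invertible functions on $\bar U_i$, modulo constants, have a basis consisting of $y_i+\sqrt{a_i}z_i$ and the three linear factors of $P_i$. These two bases together form a basis for $\bar U$. Hence
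$$
M:=\bar k[U]^\times/\bar k^\times=\bar k[U_1]^\times/\bar k^\times\oplus\bar k[U_2]^\times/\bar k^\times.
$$
Taking divisors along the boundaries gives exact sequences
$$
0\ra M\ra D\ra\Pic(\bar Y)\ra0,\qquad 0\ra M\ra D'\ra N\ra0,
$$
with permutation modules $D$ and $D'$. The pushout of $D\leftarrow M\ra D'$ is an extension of $N$ by $D$, and also an extension of $\Pic(\bar Y)$ by $D'$.

By Shapiro's lemma, every extension of a stably permutation module by a permutation module splits. This applies to the first extension. It applies to the second over each field where $Y$ is rational. The class of the second extension in $\rH^1(k,\Hom(\Pic(\bar Y),D'))$ is therefore killed by two coprime integers, and is zero. We conclude that
$$
\Pic(\bar Y)\oplus D'\simeq N\oplus D.
$$
\end{proof}

\subsection{Failure of retract rationality}

The following completes the proof of Theorem~\ref{thm:threefold}, in view of Section~\ref{sect:R}.

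\begin{prop}
The map $\rho\circ\pi$ induces a surjection
$$
Y(K)/R\ra\bP^1(\kappa).
$$
In particular, $Y(K)/R$ is infinite, and $k$-points over $0$ and $\infty$ are not $R$-equivalent.
\end{prop}

\begin{proof}
Let $\gamma:\bP^1_K\ra Y_K$ be a morphism and $f=\pi\circ\gamma$. We claim that $\rho(f(0))=\rho(f(\infty))$, and may assume that $f$ is nonconstant. The generic fiber of $\pi$ is smooth, and birational to the product of the conics with classes $(a_i,P_i)$. Its pullback by $f$ has a $K(T)$-point, given by $\gamma$. By the Lang--Nishimura lemma, so does the pullback of each conic. Thus
$$
(a_1,P_1(f))=(a_2,P_2(f))=0,
$$
and the claim follows from Corollary~\ref{coro:main}.

The rational points over $0$ and $\infty$ map to $0$ and $\infty$. Let $\xi\in\cO_K$, with residue $\bar\xi$. Then $m^{-2}P_i(r\xi)$ reduces to $(\bar\xi^3+c)/c\neq0$. It is a square, since $K$ is strictly henselian of odd residue characteristic. So $W$ has a $K$-point with $x=r\xi$, and this point maps to $\bar\xi$.
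\end{proof}

\begin{rema}
The prime $3$ is forced on us. Let $L\supseteq k$ be a strictly henselian valued field of residue characteristic $p\neq3$. Finite Galois groups over $L$ are abelian if $p=0$, and have a normal $p$-subgroup with abelian quotient otherwise. So $\fS_3$ does not occur, and $W$ is rational over $L$ by Proposition~\ref{prop:rational}.

The second equation in \eqref{eqn:W} is needed as well, since each of the surfaces $X_i$ is stably rational. In the proof of Proposition~\ref{prop:obstruction}, a Gauss valuation can make one of the values $v(a_i)$ divisible by two, but not both.
\end{rema}

\section{Universal torsors over a conic bundle}
\label{sect:torsor}

\subsection{The surface}

Let $k=\bQ(t)$, and take $m=t^2$ in Section~\ref{sect:valuation}. Put $B=t^4+3t^2$ and
$$
P=x^3-6tx^2+3Bx+t^4,\qquad G=(3x+1)(x^3+B).
$$
Both polynomials are congruent to $x^3+m^2$ modulo $3$, and
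\begin{equation}
\label{eqn:identity}
G-P=3(x^2+t)^2.
\end{equation}
The polynomial $G$ is separable and prime to $x^2+t$, hence prime to $P$. We have $\disc(x^3+B)=-27B^2$ and $\disc(P)=9t^6a$, where
$$
a=-3t\,(4t^5+24t^3+12t^2+37t+4).
$$
The values $v(a)=(1,1)$ and $v(-3)=(1,0)$ are linearly independent modulo $2$.

Let $\pi:X\ra\bP^1$ be a smooth projective relatively minimal conic bundle with generic fiber
\begin{equation}
\label{eqn:conic}
y_0^2=P\,y_1^2+3a\,G\,y_2^2.
\end{equation}
Its Brauer class is $\alpha=(P,3aG)$. Using \eqref{eqn:identity}, and the leading coefficients of $P$ and $G$, we find that the residues of $\alpha$ are
\begin{equation}
\label{eqn:residues}
\begin{array}{rl}
a & \text{at the zeros of $P$ and at $\infty$},\\
-3 & \text{at the zeros of $G$}.
\end{array}
\end{equation}
The two cubics are irreducible, as in Section~\ref{sect:threefold}. All these closed points thus have odd degree, and the residues are nontrivial. So $X$ has eight singular geometric fibers.

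\subsection{Two rational points}

Let $E$ be the elliptic curve $y^2=P(x)$. The assignment $(y_0:y_1:y_2)=(y:1:0)$ extends to a morphism
$$
\iota:E\ra X
$$
over $\bP^1$. Consider $A=(0,t^2)\in E(k)$, and let $O$ and $O'$ be the images in $X$ of the origin and of $2A$. By the duplication formula,
\begin{equation}
\label{eqn:points}
\pi(O)=\infty,\qquad \pi(O')=\tfrac94(t^2+3)^2+6t\in3\Lambda.
\end{equation}

\begin{prop}
\label{prop:points}
The points $O$ and $O'$ have the same class in $\CH_0(X)$, but are not $R$-equivalent.
\end{prop}

\begin{proof}
The map
$$
E(k)\ra\CH_0(X),\qquad Q\mapsto[\iota(Q)]-[O],
$$
is a homomorphism. The points $\iota(A)$ and $\iota(-A)$ lie on the fiber $\pi^{-1}(0)\simeq\bP^1$. Hence $A$ and $-A$ have the same image, and $2A$ maps to zero.

Now let $\gamma:\bP^1_K\ra X_K$ be a morphism such that $f=\pi\circ\gamma$ is nonconstant. Then $f^*\alpha=0$. By \eqref{eqn:residues}, the class $(a,P)$ has the same residues as $\alpha$ at $\infty$ and at the zeros of $P$, and it is unramified elsewhere. It follows that $(a,P(f))$ is unramified at every closed point of $\bP^1_K$, and comes from $\Br(K)$. The class $(-3,G)$ has the same residues as $\alpha$ at the zeros of $G$, and it is unramified elsewhere, as $\deg(G)$ is even. So $(-3,G(f))$ comes from $\Br(K)$ as well.

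By Corollary~\ref{coro:main}, $\rho\circ\pi$ is constant on $R$-equivalence classes in $X(K)$. By \eqref{eqn:points}, it sends $O$ to $\infty$ and $O'$ to $0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:torsor}}

Let $\cP\ra X$ be the universal torsor which is trivial over $O$. Choose a smooth projective compactification $\cP^c$ to which the morphism to $X$ extends. By Proposition~\ref{prop:points} and Section~\ref{sect:univ}, both $O$ and $O'$ lift to $\cP(k)$. The lifts are not $R$-equivalent in $\cP^c$, since their images in $X$ are not. Therefore $\cP$ is not retract rational.

Consider the extension $L=k(\sqrt a,\sqrt{-3})$, of degree $4$. All residues \eqref{eqn:residues} vanish over $L$. The class $\alpha_L$ is thus constant, and it is zero because $P(0)$ is a square. So $X_L$ contracts onto a Hirzebruch surface. The universal torsor of that surface is a $\bG_m^2$-torsor over a rational base, and is rational. By Lemma~\ref{lemm:contract}, $\cP_L$ is stably rational.

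Next, let $L'/k$ be an extension of odd degree containing a root $\theta$ of $P$ and a root $\theta'$ of $x^3+B$. Neither $a$ nor $-3$ is a square in $L'$. As in \eqref{eqn:disc}, the remaining quadratic factors of the two cubics define closed points with residue fields $L'(\sqrt a)$ and $L'(\sqrt{-3})$, respectively. By \eqref{eqn:residues}, the fibers over these two points are split, and we may contract a component of each. The result is a relatively minimal conic bundle with exactly four singular fibers, over
$$
\theta,\quad \theta',\quad -\tfrac13,\quad \infty.
$$
By the theorem of Colliot-Th\'el\`ene and Skorobogatov and Lemma~\ref{lemm:contract}, $\cP_{L'}$ is stably rational.

Lemma~\ref{lemm:transfer} now shows that $\cP^c$ is universally $\CH_0$-trivial. Finally, the lifts of $O$ and $O'$ are $R$-equivalent in $\cP^c$ over $L$ and over $L'$, by Section~\ref{sect:R}. The same is then true of $O$ and $O'$ in $X$. \qed

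\end{document}
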